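\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\O{\mathcal O}
\def\m{\mathfrak m}
\def\LL{\mathscr L}
\def\ord{\operatorname{ord}}
\def\geq{\geqslant}
\def\leq{\leqslant}

\subjclass[2020]{Primary 32S05; Secondary 32S25, 32S50}

\begin{document}

\title[{\L}ojasiewicz exponent and topology of surface singularities]
{{\L}ojasiewicz exponent of surface singularities, canonical cycles and topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the link of an arbitrary isolated surface singularity $f=0$ in $\C^3$ determines the {\L}ojasiewicz exponent $\LL_0(\nabla f)$ up to a factor $22\rho(f)$, where $\rho(f)$ is the highest multiplicity of a component of the tangent cone. The estimate is read off explicitly from the resolution graph. As a consequence, if $f$ and $g$ define homeomorphic surface germs, then $\LL_0(\nabla g)$ is bounded by a quadratic function of $\LL_0(\nabla f)$. The exponent two is optimal. The linear dependence on $\rho(f)$ is optimal even in topologically trivial families, and no estimate of this form holds in four or more variables.
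\end{abstract}

\maketitle

\section{Introduction}

We write $\O_n$ for the local ring of holomorphic germs at $0\in\C^n$. Let $f\in\O_n$ have an isolated singularity, by which we mean that $f(0)=0$ and that $0$ is an isolated zero of $\nabla f$. The {\it {\L}ojasiewicz exponent} $\LL_0(\nabla f)$ is the least $\alpha>0$ such that
\[
\Vert x\Vert^\alpha\leq C\Vert\nabla f(x)\Vert
\]
near the origin, for some constant $C$. Teissier \cite{T} proved that $[\LL_0(\nabla f)]+1$ is the degree of $C^0$-determinacy of $f$, where the brackets denote the integer part. Thus the exponent measures how much of the Taylor series is needed in order to fix the topology of $f$. For plane curves the topology determines, in turn, the exponent \cite{T}. The corresponding question in more variables is recalled by Bivi\`a-Ausina and Encinas at the beginning of \cite{BE}. Its version for families with constant Milnor number goes back to Teissier (see \cite{P}).

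The positive results on this question concern functions of a special form. Krasi\'nski, Oleksik and P{\l}oski \cite{KOP} expressed the exponent of a weighted homogeneous function of three variables in terms of its weights, and deduced its topological invariance within that class. Rees mixed multiplicities and Newton filtrations were used in \cite{BE} to compute the exponent of many semi-weighted homogeneous functions, and Brzostowski \cite{B} computed it for all of them (see also \cite{A}). The exponent is also constant in Newton non-degenerate $\mu$-constant families of surfaces \cite{BKO}.

Much less is available for arbitrary germs. The elementary inequalities $\mu(f)^{1/n}\leq\LL_0(\nabla f)\leq\mu(f)$ give $\LL_0(\nabla g)\leq\LL_0(\nabla f)^3$ when $f,g\in\O_3$ have the same embedded topological type. They give no such comparison when the two surfaces are merely homeomorphic, because the link does not determine the Milnor number \cite{La1}. Belotto da Silva, Fantini, N\'emethi and Pichon \cite{BFNP} proved that the link of a normal surface singularity leaves only finitely many possibilities for the combinatorics of its generic hyperplane sections and polar curves.

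In this article we determine, up to an absolute constant, how precisely the topology of a surface singularity fixes the exponent. No non-degeneracy condition is imposed. Let $f\in\O_3$ have an isolated singularity and let $X=f^{-1}(0)$. Let $\rho(f)$ be the largest exponent in the factorization of the initial form of $f$ into irreducible polynomials. Hence $\rho(f)$ is at most the multiplicity of $f$, and $\rho(f)=1$ when the tangent cone is reduced. We attach to the resolution graph of $X$ a rational number $\lambda(X)$ (see Definition \ref{deflambda}), and our main result, Theorem \ref{main}, states that
\begin{equation}\label{intro1}
\frac{\lambda(X)}{\rho(f)}\leq\LL_0(\nabla f)\leq 22\,\lambda(X)-1.
\end{equation}
If $g\in\O_3$ has an isolated singularity and its zero set is homeomorphic to $X$ as a germ, we deduce in Corollary \ref{homeo} that
\begin{equation}\label{intro2}
\LL_0(\nabla g)+1\leq 22\,\rho(f)\,\LL_0(\nabla f)\leq 22\,\LL_0(\nabla f)\big(\LL_0(\nabla f)+1\big).
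\end{equation}
The homeomorphism need not extend to $\C^3$. In particular, the link determines the order of magnitude of the exponent, and of the degrees of topological and analytic determinacy, among all germs of bounded multiplicity and among all germs with reduced tangent cone.

These estimates have the right shape. The lower bound in (\ref{intro1}) is asymptotically attained. There are homeomorphic surfaces with $\LL_0(\nabla g)+1=2\rho(f)\LL_0(\nabla f)$ and $\rho(f)=\LL_0(\nabla f)-1$ arbitrarily large, so the quadratic growth in (\ref{intro2}) does occur (Proposition \ref{pair}). Even in an ambiently topologically trivial family, $\LL_0(\nabla f)+1$ can be multiplied by $\rho(f)/2$ (Proposition \ref{family}). For $n\geq4$ the quotient of the exponents of topologically equivalent germs has no bound in terms of the multiplicity (Corollary \ref{higher}). What we leave open is stated in Remark \ref{open}.

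The key step is a comparison, on the canonical model of $X$, between the Jacobian ideal of $f$ and two objects that the link determines: the canonical cycle and the rational double points of that model. It rests on a theorem of Laufer \cite{La2} on bicanonical forms. After this comparison the only analytic datum left is the maximal ideal cycle, which is at most $\rho(f)$ times the fundamental cycle.

Section \ref{prelim} reduces the problem to the surface $X$ and collects what we need about resolutions. Section \ref{mainsection} contains the main theorem and its consequences. In Section \ref{wh} we use weighted homogeneous functions and their perturbations to prove the assertions on sharpness.

\section{The {\L}ojasiewicz exponent along the surface}\label{prelim}

Let $(X,0)\subseteq(\C^n,0)$ be a reduced analytic germ, with local ring $\O_X$ and maximal ideal $\m$. An {\it arc} in $X$ is a non-constant analytic map $\gamma:(\C,0)\to(X,0)$. For an ideal $I$ we put $\ord_\gamma(I)=\min\{\ord(h\circ\gamma):h\in I\}$, and $\ord(\gamma)=\ord_\gamma(\m)$. If $I$ is proper and has finite colength, its {\L}ojasiewicz exponent satisfies
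\begin{equation}\label{LT}
\LL_0(I)=\min\Big\{\frac pq:\m^p\subseteq\overline{I^q}\Big\}=\max_\gamma\frac{\ord_\gamma(I)}{\ord(\gamma)},
\end{equation}
by the work of Lejeune-Jalabert and Teissier \cite{LT}. Here the bar denotes integral closure. In particular,
\begin{equation}\label{val}
v(I)\leq\LL_0(I)\,v(\m)
\end{equation}
for every divisorial valuation $v$ centred at the origin.

Throughout this section and the next one, $f\in\O_3$ has an isolated singularity and $X=f^{-1}(0)$. This is a normal Gorenstein surface germ. We denote by $J$ the ideal of $\O_X$ generated by the partial derivatives of $f$. The arcs that compute $\LL_0(\nabla f)$ need not lie in $X$, but they can be moved into $X$ at the cost of a factor two.

\begin{lem}\label{restrict}
We have $\LL_0(J)\leq\LL_0(\nabla f)\leq2\LL_0(J)-1$.
\end{lem}

\begin{proof}
The first inequality is clear from (\ref{LT}). Put $L=\LL_0(\nabla f)$, so that $L\geq1$, and take an arc $\gamma$ in $\C^3$ on which $L$ is attained. We work with convergent Puiseux series, and we normalize orders so that $\ord(\gamma)=1$. If $\gamma$ lies in $X$ there is nothing to prove. Otherwise $q=\ord(f\circ\gamma)$ is finite, and the chain rule gives $q\geq L+1$.

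For $k\geq1$, let $c_k\geq0$ be the least order along $\gamma$ of a partial derivative of $f$ of order $k$. Then $c_1=L$, and $c_\nu=0$ for the multiplicity $\nu$ of $f$. Choose a general vector $e\in\C^3$. It is not tangent to $\gamma$, and the coefficient of $s^k$ in $f(\gamma+se)$ has order $c_k$ for $1\leq k\leq\nu$. By the Newton--Puiseux theorem, the equation $f(\gamma+se)=0$ has a solution $s$ of order
\[
\delta=\max_{1\leq k\leq\nu}\frac{q-c_k}{k}\geq\frac q\nu>0.
\]
We have $c_k+k\delta\geq q$ for all $k\geq1$. The arc $\eta=\gamma+se$ lies in $X$ and has order $\min\{1,\delta\}\leq1$. Taylor's formula yields
\[
\ord_\eta(J)\geq\min_{k\geq1}\{c_k+(k-1)\delta\}\geq\max\big\{q-\delta,\ \min\{L,\delta\}\big\}.
\]
If $\delta\leq q/2$, then $q-\delta\geq(L+1)/2$. If $\delta>q/2$, then $\min\{L,\delta\}\geq(L+1)/2$. In both cases $\LL_0(J)\geq(L+1)/2$.
\end{proof}

We refer to \cite{Nem} for the standard facts about resolutions of normal surface singularities. Let $Y\to X$ be a resolution, with exceptional curves $E_1,\dots,E_s$. Their union is connected and their intersection matrix is negative definite. The {\it fundamental cycle} $Z_{\min}=\sum z_iE_i$ is the least non-zero effective integral cycle $Z$ such that $Z\cdot E_i\leq0$ for all $i$. It depends only on the intersection matrix, and $z_i\geq1$ for all $i$. The {\it maximal ideal cycle} is $Z_{\max}=\sum m_iE_i$, where $m_i=\ord_{E_i}(\m)$. It depends on the analytic structure of $X$.

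\begin{lem}\label{cycles}
On every resolution of $X$ we have $Z_{\min}\leq Z_{\max}\leq\rho(f)Z_{\min}$.
\end{lem}

\begin{proof}
Let $\ell$ be a general linear form. Its divisor on $Y$ is $Z_{\max}+H$, where $H$ is the strict transform of the plane curve $X\cap\{\ell=0\}$. Hence $Z_{\max}\cdot E_i=-H\cdot E_i\leq0$ for all $i$, which gives the first inequality.

Let $R=\max_im_i/z_i$. The rational cycle $W=RZ_{\min}-Z_{\max}$ is effective and has a zero coefficient. We claim that there is an index $i$ such that $m_i=Rz_i$ and $Z_{\max}\cdot E_i<0$. If $W=0$, this follows from $Z_{\max}^2<0$. If $W\neq0$, connectedness provides a curve $E_i$ that meets the support of $W$ and is not contained in it. Then $W\cdot E_i>0$, and therefore
\[
Z_{\max}\cdot E_i=R\,Z_{\min}\cdot E_i-W\cdot E_i<0.
\]

For this index, some branch of $X\cap\{\ell=0\}$ has a strict transform meeting $E_i$. The multiplicity of that branch is at least $m_i$. So the initial form of $f|_{\ell=0}$ is divisible by the $m_i$-th power of a linear form. A general line of $\mathbb P^2$ is transverse to the reduced projectivized tangent cone of $X$. Hence no linear factor of that initial form has exponent greater than $\rho(f)$. We conclude that $R\leq m_i\leq\rho(f)$.
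\end{proof}

We end this section with two known results. By the {\it resolution graph} we mean the dual graph of the minimal good resolution, weighted by genera and self-intersections.

\begin{thm}[Neumann \cite{Neu}]\label{neumann}
The oriented link of a normal surface singularity determines its resolution graph. Two normal surface singularities with isomorphic local fundamental groups have the same resolution graph, unless both are cyclic quotient singularities or they form a pair of dual cusps.
\end{thm}

\begin{thm}\label{laufer}
Let $K$ be a canonical divisor on the minimal resolution $\widetilde X$ of a small Stein representative of a normal surface singularity. Then:
\begin{enumerate}
\item[(a)] $H^1(\widetilde X,\O(jK))=0$ for all $j\geq1$;
\item[(b)] the sheaf $\O(2K)$ is generated by its global sections.
\end{enumerate}
\end{thm}

Part (a) is the Grauert--Riemenschneider vanishing theorem for $K$ plus a relatively nef divisor (see \cite{Nem}). Part (b) is due to Laufer \cite[Theorem 3.1]{La2}.

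\section{Canonical models}\label{mainsection}

The dualizing sheaf of $X$ is generated by the form
\[
\omega=\frac{dx_1\wedge dx_2}{\partial f/\partial x_3}.
\]
The forms $dx_i\wedge dx_j$ generate the submodule $J\omega$. In particular, $dg\wedge dh\in J\omega$ for all $g,h\in\O_X$.

Let $\widetilde X\to X$ be the minimal resolution. The divisor of $\omega$ on $\widetilde X$ is $-Z_K$, where $Z_K$ is the {\it canonical cycle}. This cycle is determined by the equations $Z_K\cdot E=-K\cdot E$, where $E$ runs over the exceptional curves. It is effective, because $K\cdot E\geq0$ for all of them.

The {\it canonical model} $X'$ is obtained from $\widetilde X$ by contracting the exceptional curves $E$ with $K\cdot E=0$. These are the smooth rational curves of self-intersection $-2$. The singular points of $X'$ are rational double points, the map $\widetilde X\to X'$ is crepant, and the canonical divisor of $X'$ is ample over $X$. If $X$ is itself a rational double point, then $X'=X$ and $Z_K=0$.

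\begin{lem}\label{blowup}
For $j\geq0$, let $I_j\subseteq\O_X$ be the ideal of the functions whose divisor on $\widetilde X$ is at least $jZ_K$. Then $I_4\O_{\widetilde X}=\O(-4Z_K)$, and $X'$ is the blow-up of $X$ along $I_4$.
\end{lem}

\begin{proof}
Multiplication by $\omega^j$ identifies $I_j$ with the sections of $\O(jK)$ near the exceptional set. So the first assertion follows from Theorem \ref{laufer}(b). The exceptional set is a compact curve, and hence two general sections of $\O(2K)$ have no common zero near it. They give exact sequences
\[
0\to\O((j-2)K)\to\O(jK)^{\oplus2}\to\O((j+2)K)\to0.
\]
By Theorem \ref{laufer}(a) we get $I_{j+2}=I_2I_j$ for $j\geq3$. Thus $I_{4j+4}=I_2^2I_{4j}\subseteq I_4I_{4j}$ for $j\geq1$, and so $I_{4j}=I_4^j$. Since the canonical divisor of $X'$ is ample over $X$, we have $X'=\operatorname{Proj}\bigoplus_jI_{4j}=\operatorname{Proj}\bigoplus_jI_4^j$.
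\end{proof}

Let $p\in X'$ be a point over the origin, and let $\omega_p$ generate the dualizing sheaf of $X'$ at $p$. Write $\omega_p=\zeta_p\,\omega$. The divisor of $\zeta_p$ on $\widetilde X$ coincides with $Z_K$ near the fibre over $p$, so $\zeta_p\in\O_{X',p}$. Define an ideal $J_p\subseteq\O_{X',p}$ by requiring that the forms $dg\wedge dh$, with $g,h\in\O_{X',p}$, generate $J_p\omega_p$. If $p$ is a smooth point, then $J_p$ is the unit ideal. If $p$ is a rational double point with equation $F(y_1,y_2,y_3)=0$, then $J_p$ is generated by the partial derivatives of $F$.

\begin{prop}\label{sandwich}
For every point $p\in X'$ over the origin we have
\[
\zeta_p^{9}J_p\subseteq J\O_{X',p}\subseteq\zeta_pJ_p.
\]
\end{prop}

\begin{proof}
The forms $dx_i\wedge dx_j$ belong to $J_p\omega_p=\zeta_pJ_p\omega$. This is the second inclusion.

By Lemma \ref{blowup}, there is an element $g_0\in I_4$ which equals $\zeta_p^4$ times a unit of $\O_{X',p}$. Moreover, the germ $(X',p)$ is embedded in an affine space by finitely many functions $y_j=g_j/g_0$ with $g_j\in I_4$. We include among them the coordinates $x_i=x_ig_0/g_0$. The forms $dy_i\wedge dy_j$ generate $J_p\omega_p$. From $g_0\,dy_j=dg_j-y_j\,dg_0$ we obtain
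\[
g_0^2\,dy_i\wedge dy_j=dg_i\wedge dg_j-y_i\,dg_0\wedge dg_j-y_j\,dg_i\wedge dg_0.
\]
Since $g_0,g_i,g_j\in\O_X$, the right-hand side lies in $J\O_{X',p}\,\omega$. Therefore $\zeta_p^8J_p\omega_p\subseteq J\O_{X',p}\,\omega$, which is the first inclusion.
\end{proof}

We next describe the contribution of the singular points of $X'$. Each of them has a weighted homogeneous equation $F$, with the following weights $w=(w_1,w_2,w_3)$ and degree $d_p$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l|l}
\text{type}&F&w&d_p\\ \hline
A_k,\ k\text{ odd}&y_1y_2+y_3^{k+1}&(\frac{k+1}2,\frac{k+1}2,1)&k+1\\
A_k,\ k\text{ even}&y_1y_2+y_3^{k+1}&(k+1,k+1,2)&2k+2\\
D_k&y_1^2+y_2^2y_3+y_3^{k-1}&(k-1,k-2,2)&2k-2\\
E_6&y_1^2+y_2^3+y_3^4&(6,4,3)&12\\
E_7&y_1^2+y_2^3+y_2y_3^3&(9,6,4)&18\\
E_8&y_1^2+y_2^3+y_3^5&(15,10,6)&30
\end{array}
\]

Let $\sigma:Y\to\widetilde X$ be the blow-up of the point where the two middle curves meet, in each chain of type $A_k$ with $k$ even. For a singular point $p$ of $X'$, we denote by $E_p\subseteq Y$ its {\it central curve}. This is the middle curve for $A_k$ with $k$ odd, the new curve for $A_k$ with $k$ even, and the curve of the trivalent vertex of the Dynkin diagram in the other cases. It is the exceptional curve of the weighted blow-up of $(X',p)$, and $\ord_{E_p}$ is the $w$-order on $\O_{X',p}$ (see \cite{OW}).

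\begin{lem}\label{rdp}
Let $p$ be a singular point of $X'$. Then $\ord_{E_p}(J_p)\geq d_p/2$. Moreover, for every non-zero proper ideal $I\subseteq\O_{X',p}$ and every arc $\gamma$ in $(X',p)$,
\[
\ord_\gamma(J_p)\leq\frac{d_p}{\ord_{E_p}(I)}\,\ord_\gamma(I).
\]
\end{lem}

\begin{proof}
The derivative $\partial F/\partial y_j$ has $w$-degree $d_p-w_j\geq d_p/2$. This proves the first assertion.

Let $\kappa=\min_j\ord(y_j\circ\gamma)/w_j$. Then $y_j(\gamma(s))=s^{\kappa w_j}(a_j+o(1))$, where $a=(a_1,a_2,a_3)\neq0$. Some derivative $\partial F/\partial y_j$ does not vanish at $a$, and its order along $\gamma$ is $\kappa(d_p-w_j)$. Hence $\ord_\gamma(J_p)\leq\kappa d_p$. On the other hand, a function of $w$-order $k$ has order at least $\kappa k$ along $\gamma$. Thus $\ord_\gamma(I)\geq\kappa\ord_{E_p}(I)$.
\end{proof}

\begin{defn}\label{deflambda}
On the resolution $Y$ consider the effective cycle
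\[
\Theta=\sigma^*Z_K+\sum_{p\in\operatorname{Sing}X'}\frac{d_p}{2}\,E_p.
\]
If $Z$ is an exceptional cycle on $Y$ all of whose coefficients are positive, we put
\[
\lambda(Z)=\min\{c\in\R:\Theta\leq cZ\}.
\]
Finally, we set $\lambda(X)=\lambda(Z_{\min})$.
\end{defn}

The resolution graph determines the intersection matrix of $\widetilde X$ and the numbers $K\cdot E$, by successive contraction of $(-1)$-curves. These data determine $Z_K$, the types of the singular points of $X'$, the intersection matrix of $Y$, and the cycles $\Theta$ and $Z_{\min}$. By Theorem \ref{neumann}, $\lambda(X)$ is therefore an invariant of the oriented link of $X$.

We can now prove the main result.

\begin{thm}\label{main}
Let $f\in\O_3$ have an isolated singularity and let $X=f^{-1}(0)$. Then
\begin{equation}\label{analytic}
\lambda(Z_{\max})\leq\LL_0(\nabla f)\leq22\,\lambda(Z_{\max})-1,
\end{equation}
and
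\begin{equation}\label{topological}
\frac{\lambda(X)}{\rho(f)}\leq\LL_0(\nabla f)\leq22\,\lambda(X)-1.
\end{equation}
\end{thm}

\begin{proof}
Put $c=\lambda(Z_{\max})$. Let $E$ be an exceptional curve of $Y$. By the second inclusion of Proposition \ref{sandwich} and the first assertion of Lemma \ref{rdp}, $\ord_E(J)$ is at least the coefficient of $E$ in $\Theta$. Then (\ref{val}) gives $\Theta\leq\LL_0(J)Z_{\max}$, that is, $c\leq\LL_0(J)$.

Conversely, let $\gamma$ be an arc in $X$. We use the same letter for its lifts to $X'$ and to $Y$, and we let $p\in X'$ be the origin of the first lift. Since $\sigma^*Z_K\leq cZ_{\max}$ and $\m\O_Y\subseteq\O(-Z_{\max})$, we have
\[
\ord(\zeta_p\circ\gamma)=\gamma\cdot\sigma^*Z_K\leq c\,(\gamma\cdot Z_{\max})\leq c\ord(\gamma).
\]
If $p$ is a smooth point, then $\ord_\gamma(J_p)=0$. If $p$ is singular, then $d_p/2\leq c\ord_{E_p}(\m)$, and Lemma \ref{rdp} applied to $I=\m\O_{X',p}$ shows that
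\[
\ord_\gamma(J_p)\leq2c\ord(\gamma).
\]
In both cases, the first inclusion of Proposition \ref{sandwich} yields
\[
\ord_\gamma(J)\leq9\ord(\zeta_p\circ\gamma)+\ord_\gamma(J_p)\leq11c\ord(\gamma).
\]
By (\ref{LT}) we conclude that $c\leq\LL_0(J)\leq11c$. Now (\ref{analytic}) follows from Lemma \ref{restrict}. Lemma \ref{cycles} gives $\lambda(X)/\rho(f)\leq c\leq\lambda(X)$, and this proves (\ref{topological}).
\end{proof}

\begin{ex}\label{basic}
If $f$ is homogeneous of degree $d\geq3$, there is a single exceptional curve $E$ and $Z_K=(d-2)E$. Thus $\lambda(X)=d-2$, while $\LL_0(\nabla f)=d-1$. For the singularity $A_k$ we have $Z_K=0$, $\lambda(X)=(k+1)/2$ and $\LL_0(\nabla f)=k$. So both summands of $\Theta$ are needed.

For $f=x^2+y^3+z^{6k}$ the graph is a chain formed by an elliptic curve of self-intersection $-1$ and $k-1$ rational $(-2)$-curves. The fundamental cycle is reduced, and $Z_K$ has coefficients $k,k-1,\dots,1$. We find $\lambda(X)=k$ and $\LL_0(\nabla f)=6k-1$. Hence the constant $22$ in Theorem \ref{main} cannot be replaced by a number less than $6$.
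\end{ex}

\begin{cor}\label{homeo}
Let $f,g\in\O_3$ have isolated singularities, and suppose that the germs $(f^{-1}(0),0)$ and $(g^{-1}(0),0)$ are homeomorphic. Then
\[
\LL_0(\nabla g)+1\leq22\,\rho(f)\,\LL_0(\nabla f)\leq22\,\LL_0(\nabla f)\big(\LL_0(\nabla f)+1\big).
\]
\end{cor}

\begin{proof}
The multiplicity of $f$ is at most $\LL_0(\nabla f)+1$, which gives the second inequality. If the two surfaces have the same resolution graph, the first inequality follows by applying (\ref{topological}) to $f$ and to $g$.

The two local fundamental groups are isomorphic, so it remains to consider the exceptions in Theorem \ref{neumann}. A cyclic quotient hypersurface singularity is of type $A_k$, and $k+1$ is the order of its local fundamental group. In this case the graphs coincide after all.

Suppose that the surfaces are dual cusps. The exceptional set of the minimal resolution of a cusp is a cycle of rational curves. The cusp is a hypersurface only if $-K^2\leq3$, and $-K^2$ is the number of curves in the cycle of the dual cusp \cite{Na}. Hence the cycle of $g^{-1}(0)$ has $r\leq3$ curves, and its Euler characteristic is $r$. A cusp has geometric genus one, so Laufer's formula \cite{La1} gives $\mu(g)=12+K^2+r-1\leq13$. Then $\LL_0(\nabla g)+1\leq14$, and the inequality holds because $\rho(f)\LL_0(\nabla f)\geq1$.
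\end{proof}

By the topological triviality theorem announced in \cite{OAI}, Corollary \ref{homeo} applies to nearby members of any $\mu$-constant family in $\C^3$. None of our proofs depends on that theorem.

\begin{cor}\label{determinacy}
Under the hypotheses of Theorem \ref{main}, the degree of $C^0$-determinacy of $f$ and its degree of determinacy for analytic right equivalence both lie between $\lambda(X)/\rho(f)$ and $66\,\lambda(X)$.
\end{cor}

\begin{proof}
Put $L=\LL_0(\nabla f)$. The first degree is $[L]+1$, by \cite{T}, and it does not exceed the second. Let $\m_3$ be the maximal ideal of $\O_3$, let $J(f)\subseteq\O_3$ be the Jacobian ideal, and let $k=\lceil3L\rceil$. By (\ref{LT}) and the Brian\c{c}on--Skoda theorem \cite{HS}, we have $\m_3^k\subseteq\overline{J(f)^3}\subseteq J(f)$. Hence $\m_3^{k+2}\subseteq\m_3^2J(f)$, and $f$ is $(k+1)$-determined by the finite determinacy theorem. Since $k+1\leq3(L+1)$, both bounds follow from (\ref{topological}).
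\end{proof}

\section{Sharpness via weighted homogeneous functions}\label{wh}

Suppose that $f\in\O_3$ has an isolated singularity and is weighted homogeneous of degree $d$ with respect to $(w_1,w_2,w_3)$, where $d\geq2w_i$ for all $i$. Then, by \cite{KOP},
\begin{equation}\label{kop}
\LL_0(\nabla f)=\frac{d}{\min_iw_i}-1.
\end{equation}
Laufer \cite{La1} observed that weighted homogeneous surfaces with different weights can have the same link. The following pairs of this kind show that Corollary \ref{homeo} is optimal up to the value of its constant.

\begin{prop}\label{pair}
Let $a\geq3$ be odd, and let
\[
f=y^a+zx^a+z^{a+2},\qquad g=x^2+y^a+z^{2a(a+1)}.
\]
The surfaces $X=f^{-1}(0)$ and $g^{-1}(0)$ have the same resolution graph, and
\begin{align*}
\rho(f)&=a,&\LL_0(\nabla f)&=a+1,\\
\lambda(X)&=(a-2)(a+1),&\LL_0(\nabla g)+1&=2a(a+1).
\end{align*}
\end{prop}

\begin{proof}
Both functions have isolated singularities. The function $f$ has weights $(a+1,a+2,a)$ and degree $a(a+2)$, and its initial form is $y^a$. The function $g$ has weights $(a(a+1),2(a+1),1)$ and degree $2a(a+1)$. The two exponents follow from (\ref{kop}).

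The graphs are star-shaped, and we compute them as in \cite{OW}. Each punctured surface has exactly one $\C^*$-orbit with non-trivial isotropy, and that isotropy group has order $a+1$. The orbit is the $x$-axis for $f$, and the curve $z=0$ for $g$. In both cases the rational Euler number $-d/(w_1w_2w_3)$ equals $-1/(a+1)$. This forces the central curve $C_0$ to have self-intersection $-1$, with a single arm $C_1,\dots,C_a$ formed by $(-2)$-curves.

For $g$, the central curve is birational to $x^2+y^a+1=0$ and has genus $(a-1)/2$. For $f$, it is birational to the quotient of the Fermat curve $x^a+y^a+1=0$ by the action $(x,y)\mapsto(\epsilon x,\epsilon^2y)$, where $\epsilon^a=1$. Since $a$ is odd, this action is free on the projective closure, and the genus is again $(a-1)/2$. So the graphs coincide.

The fundamental cycle is reduced and $Z_K=(a-2)\sum_{i=0}^a(a+1-i)C_i$. The canonical model has one singular point, of type $A_a$, whose central curve has coefficient $(a-1)(a+1)/2$ in $\Theta$. The largest coefficient of $\Theta$ is therefore $(a-2)(a+1)$.
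\end{proof}

For these pairs $\LL_0(\nabla g)+1=2\rho(f)\LL_0(\nabla f)$. Moreover, the quotient of $\LL_0(\nabla f)$ by the lower bound $\lambda(X)/\rho(f)$ is $a/(a-2)$, which tends to $1$.

The two surfaces above have different Milnor numbers. We show next that a factor proportional to $\rho(f)$ remains necessary when the embedded topology is fixed. Our functions are weighted L\^e--Yomdin singularities in the sense of \cite{ABLM}. The singular curve of their principal part moves off the plane $x=0$, and its multiplicity drops. The construction was suggested by the examples of Brian\c{c}on and Speder \cite{BS}, and by those of Ruas and Silva \cite{RS}, in which the multiplicity of a double curve changes in a topologically trivial family.

\begin{prop}\label{family}
Let $b\geq2$ and $D=2b(b+1)$. Put $f_t=\Phi_t+y^D$, where
\[
\Phi_t=(y^{b+1}-z^b)^2+z^{2b-2}(xy-tz)^2+(x^b-t^by)^{2b+2}.
\]
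For all small $t\in\C$, the functions $f_t$ have isolated singularities with the same Milnor number, their zero sets are ambiently homeomorphic, and $\rho(f_t)=2b$. Moreover,
\[
\LL_0(\nabla f_0)+1=D,\qquad\LL_0(\nabla f_t)+1=bD\quad\text{for }t\neq0.
\]
\end{prop}

\begin{proof}
The initial form of $f_t$ is $(1+t^2)z^{2b}$, so $\rho(f_t)=2b$. The polynomial $\Phi_t$ is weighted homogeneous of degree $D$ for the weights $(1,b,b+1)$. The monomial $y^D$ has weighted degree $D+r$, where $r=(b-1)D$. Below, $c$ denotes a positive constant whose value may change.

{\it The critical set of $\Phi_0$.} We claim that it is the curve $\Sigma=\{x=0,\ y^{b+1}=z^b\}$. This is immediate at the points with $xyz=0$. Suppose that there is a critical point with $xyz\neq0$. Put $e=b(b+1)$, $U=y^{b+1}$, $V=z^b$, $M=x^2y^2z^{2b-2}$ and $P=x^D$. The critical equations are
\[
M+eP=0,\qquad(b+1)(U-V)U+M=0,\qquad b(U-V)V=(b-1)M.
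\]
Hence $U=-b\kappa$, $V=(b^2-1)\kappa$, $M=-e(e-1)\kappa^2$ and $P=(e-1)\kappa^2$, for some $\kappa\neq0$. The identity $M^e=PU^{2b}V^{2b^2-2}$ becomes
\[
e^e(e-1)^{e-1}=b^{2b}(b^2-1)^{2b^2-2}.
\]
This is impossible, because $e-1>1$ is prime to $b(b^2-1)$.

{\it Coordinates near $\Sigma$.} Let $B$ be a small open ball centred at $(0,1)\in\C^2$. The map
\[
(\tau,\xi,\eta)\mapsto(x,y,z)=(\tau\xi,\tau^b,\tau^{b+1}\eta)
\]
is locally biholomorphic on $\C^*\times B$. Its image $\Omega$ is a $\C^*$-invariant neighbourhood of $\Sigma\smallsetminus\{0\}$. In these coordinates $f_t=\tau^D(\varphi_t+\tau^r)$, where
\[
\varphi_t=(1-\eta^b)^2+\eta^{2b-2}(\xi-t\eta)^2+(\xi^b-t^b)^{2b+2}.
\]
The function $\varphi_t$ has a non-degenerate critical point at $(t,1)$, with value zero. If $B$ and $t$ are small, the Morse lemma provides coordinates $(u,v)$ near $\overline B$, holomorphic in $t$, in which
\begin{equation}\label{normal}
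f_t=\tau^D(uv+\tau^r).
\end{equation}

{\it Away from $\Sigma$.} Write each point $p\neq0$ as $(sq_1,s^bq_2,s^{b+1}q_3)$, with $s>0$ and $q$ in the unit sphere $S$. Then
\[
f_t(p)=s^D\big(\Phi_t(q)+s^rq_2^D\big).
\]
On the compact set $S\smallsetminus\Omega$ the differential of $\Phi_0$ does not vanish, and $\Phi_0|_S$ is a submersion at its zeros. Both properties persist for $\Phi_t(q)+s^rq_2^D$ when $s$ and $t$ are small. Thus, outside $\Omega$, the surface $f_t^{-1}(0)$ is transverse to the levels of $s$, and
\begin{equation}\label{outside}
\Vert\nabla f_t(p)\Vert\geq c\,s^{D-1}\geq c\Vert p\Vert^{D-1}.
\end{equation}

{\it The Milnor number and the topology.} By (\ref{normal}) and (\ref{outside}), the origin is the only critical point of $f_t$ in a neighbourhood that does not depend on $t$. Hence $\mu(f_t)$ is constant.

In $\Omega$, the function $\log s-\log|\tau|$ is a smooth function of $(\xi,\eta)$. The vector field $\tau\partial_\tau+ru\partial_u$ is tangent to $f_t^{-1}(0)$, and the derivative of $\log s$ along its real flow is $1+O(|u|)$. This is positive if $B$ and $t$ are small enough. So $f_t^{-1}(0)$ is transverse to all the levels $0<s\leq s_0$, with $s_0$ independent of $t$. Its intersections with these levels form a smooth family of submanifolds of $S$, parametrized by $(s,t)$. By the isotopy extension theorem, all the germs $(\C^3,f_t^{-1}(0))$ are homeomorphic to the cone over the same pair.

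{\it The exponent for $t\neq0$.} From (\ref{normal}) we get
\[
|\tau\partial_\tau f_t|+|\partial_uf_t|+|\partial_vf_t|\geq c|\tau|^{bD}.
\]
These three vector fields have Euclidean length $O(|\tau|)$, and $\Vert p\Vert=O(|\tau|)$. Together with (\ref{outside}), this shows that $\LL_0(\nabla f_t)\leq bD-1$.

For the reverse inequality put $y=x^b\eta_1$ and $z=x^{b+1}\eta_2$. Then
\[
f_t=x^D\big(\Phi_t(1,\eta_1,\eta_2)+x^r\eta_1^D\big).
\]
The function $\Phi_t(1,\cdot,\cdot)$ has a non-degenerate critical point with value zero at $\eta^0=(t^{-b},t^{-b-1})$. The implicit function theorem gives an arc $(\eta_1,\eta_2)=\eta^0+O(x^r)$ on which $\partial f_t/\partial y=\partial f_t/\partial z=0$. This arc has order one, and $f_t$ has order $D+r=bD$ along it. So $\nabla f_t$ has order $bD-1$ along it.

{\it The exponent for $t=0$.} Along the $x$-axis $\nabla f_0$ has order $D-1$. By (\ref{outside}), it remains to prove that $\Vert\nabla f_0(p)\Vert\geq c\Vert p\Vert^{D-1}$ for small $p\in\Omega$. Let $\delta=|\xi|+|\eta-1|$. The derivatives with respect to $\xi$ and $\eta$ give
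\begin{equation}\label{first}
\Vert\nabla f_0\Vert\geq c|\tau|^{D-1}\delta\geq c|x|^{D-1}.
\end{equation}
The vector field $\theta=\tau\partial_\tau-\xi\partial_\xi=by\,\partial_y+(b+1)z\,\partial_z$ has length $O(|\tau|^b)$, and
\[
\theta f_0=\tau^D\big(bD\tau^r+O(\delta^2)\big).
\]
Fix a small $\varepsilon>0$. If $\delta^2\leq\varepsilon|\tau|^r$, we obtain $\Vert\nabla f_0\Vert\geq c|\tau|^{bD-b}$. Otherwise (\ref{first}) gives
\[
\Vert\nabla f_0\Vert\geq c|\tau|^{D-1+r/2}\geq c|\tau|^{bD-b},
\]
because $r/2\geq b-1$. In both cases $\Vert\nabla f_0\Vert\geq c|y|^{D-1}$. Since $|z|\leq|y|$ for small $p\in\Omega$, this inequality and (\ref{first}) complete the proof.
\end{proof}

\begin{cor}\label{higher}
Let $n\geq4$. The quotient $\LL_0(\nabla g)/\LL_0(\nabla f)$ is unbounded as $f,g\in\O_n$ range over the pairs of isolated singularities of multiplicity two with ambiently homeomorphic zero sets.
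\end{cor}

\begin{proof}
Add $x_4^2+\cdots+x_n^2$ to the functions of Proposition \ref{family}. This changes neither the Milnor numbers nor the {\L}ojasiewicz exponents. The embedded topological type is constant by the theorem of L\^e and Ramanujam \cite{LR}, and the quotient of the exponents is greater than $b$.
\end{proof}

\begin{rem}\label{open}
We have not determined the best constants. The one in Theorem \ref{main} lies between $6$ and $22$, and the one in Corollary \ref{homeo} lies between $2$ and $22$.

One can also ask for the infimum of the numbers $\kappa$ such that $\LL_0(\nabla g)=O(\LL_0(\nabla f)^\kappa)$ for all equivalent $f,g\in\O_3$. For homeomorphic surface germs it is exactly $2$, by Corollary \ref{homeo} and Proposition \ref{pair}. For ambiently homeomorphic germs, Corollary \ref{homeo} and Proposition \ref{family} only show that it lies between $3/2$ and $2$. For $n\geq4$ we have no upper bound better than the one given by the Milnor number.
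\end{rem}

\begin{thebibliography}{99}

\bibitem{A} O.~M. Abderrahmane, {\it The {\L}ojasiewicz exponent for weighted homogeneous polynomial with isolated singularity}, arXiv:1503.02475.

\bibitem{ABLM} E. Artal Bartolo, J. Fern\'andez de Bobadilla, I. Luengo and A. Melle-Hern\'andez, {\it Milnor number of weighted-L\^e--Yomdin singularities}, Int. Math. Res. Not. (2010), 4301--4318.

\bibitem{BFNP} A. Belotto da Silva, L. Fantini, A. N\'emethi and A. Pichon, {\it Polar exploration of complex surface germs}, Trans. Amer. Math. Soc. {\bf 375} (2022), 6747--6767.

\bibitem{BE} C. Bivi\`a-Ausina and S. Encinas, {\it {\L}ojasiewicz exponent of families of ideals, Rees mixed multiplicities and Newton filtrations}, Rev. Mat. Complut. {\bf 26} (2013), 773--798.

\bibitem{BS} J. Brian\c{c}on and J.-P. Speder, {\it La trivialit\'e topologique n'implique pas les conditions de Whitney}, C. R. Acad. Sci. Paris S\'er. A {\bf 280} (1975), 365--367.

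\bibitem{B} S. Brzostowski, {\it The {\L}ojasiewicz exponent of semiquasihomogeneous singularities}, Bull. Lond. Math. Soc. {\bf 47} (2015), 848--852.

\bibitem{BKO} S. Brzostowski, T. Krasi\'nski and G. Oleksik, {\it The {\L}ojasiewicz exponent in non-degenerate deformations of surface singularities}, Ann. Polon. Math. {\bf 127} (2021), 165--175.

\bibitem{HS} C. Huneke and I. Swanson, {\it Integral closure of ideals, rings, and modules}, Cambridge University Press, 2006.

\bibitem{KOP} T. Krasi\'nski, G. Oleksik and A. P{\l}oski, {\it The {\L}ojasiewicz exponent of an isolated weighted homogeneous surface singularity}, Proc. Amer. Math. Soc. {\bf 137} (2009), 3387--3397.

\bibitem{La1} H.~B. Laufer, {\it On $\mu$ for surface singularities}, Proc. Sympos. Pure Math. {\bf 30}, Part 1 (1977), 45--49.

\bibitem{La2} H.~B. Laufer, {\it Weak simultaneous resolution for deformations of Gorenstein surface singularities}, Proc. Sympos. Pure Math. {\bf 40}, Part 2 (1983), 1--29.

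\bibitem{LR} L\^e D.~T. and C.~P. Ramanujam, {\it The invariance of Milnor's number implies the invariance of the topological type}, Amer. J. Math. {\bf 98} (1976), 67--78.

\bibitem{LT} M. Lejeune-Jalabert and B. Teissier, {\it Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e}, Ann. Fac. Sci. Toulouse Math. {\bf 17} (2008), 781--859.

\bibitem{Na} I. Nakamura, {\it Inoue--Hirzebruch surfaces and a duality of hyperbolic unimodular singularities. I}, Math. Ann. {\bf 252} (1980), 221--235.

\bibitem{Nem} A. N\'emethi, {\it Normal surface singularities}, Springer, 2022.

\bibitem{Neu} W.~D. Neumann, {\it A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves}, Trans. Amer. Math. Soc. {\bf 268} (1981), 299--344.

\bibitem{OAI} OpenAI, {\it Topological triviality of $\mu$-constant families of surface singularities}, preprint, September 2026, \url{https://github.com/openai/math}.

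\bibitem{OW} P. Orlik and P. Wagreich, {\it Isolated singularities of algebraic surfaces with $\C^*$ action}, Ann. of Math. {\bf 93} (1971), 205--228.

\bibitem{P} A. P{\l}oski, {\it Semicontinuity of the {\L}ojasiewicz exponent}, arXiv:1102.4730.

\bibitem{RS} M.~A.~S. Ruas and O.~N. Silva, {\it Whitney equisingularity of families of surfaces in $\C^3$}, Math. Proc. Cambridge Philos. Soc. {\bf 166} (2019), 353--369.

\bibitem{T} B. Teissier, {\it Vari\'et\'es polaires. I. Invariants polaires des singularit\'es d'hypersurfaces}, Invent. Math. {\bf 40} (1977), 267--292.

\end{thebibliography}

\end{document}
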